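\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\rot}{\mathsf{R}}
\newcommand{\refl}{\underline{\mathsf{R}}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Fcal}{\mathcal{F}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\dive}{\operatorname{div}}

\title{Global rigidity of the Lawson surfaces under a single rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

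\begin{document}

\begin{abstract}
Suppose a closed embedded minimal surface in the round three-sphere is preserved by a rotation of order $k\ge3$ about a great circle, which it meets in $2m\ge4$ points. We prove that if its genus has the least possible value $(m-1)(k-1)$, then it is the Lawson surface $\xi_{m-1,k-1}$. No reflection and no symmetry permuting the $2m$ points is assumed. Thus no Lawson surface of genus at least two can ``flap its wings'', by any amount, while keeping this rotation. Also $\xi_{2,1}$ is the only embedded minimal surface of genus two with a symmetry of order three.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background and summary of the results}

Closed embedded minimal surfaces in $\Sph^3$ have been classified only in genus zero and in genus one \cite{Brendle}. In higher genus the basic examples are Lawson's surfaces $\xi_{m-1,k-1}$ \cite{Lawson}, of genus $(m-1)(k-1)$. For large $k$ they desingularize $m$ great spheres meeting at equal angles along a circle. Kapouleas asked whether these angles can be changed \cite[Section 4.2]{Kap}. Kapouleas and Wiygul \cite{KW1} computed the index and nullity of $\xi_{g,1}$ and deduced that this surface is isolated. The problem behind these local statements is a global one: to recognize the Lawson surfaces among all embedded minimal surfaces.

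The published answers require a large group. Kapouleas and Wiygul \cite{KW2} assume the genus and the full symmetry group of $\xi_{m-1,k-1}$, and large subgroups are treated in \cite{BWW,KLW}. For $\xi_{g,1}$, Karpukhin and Schulz \cite{KS} list the case of the side-preserving subgroup, of order $8(g+1)$, as open. In genus two Espinar and P\'erez \cite{EP} obtain uniqueness from a dihedral group of order eight.

In Theorem \ref{main} we show that \emph{one rotation of order $k\ge3$ and the genus suffice}. The axis is assumed to meet the surface in $2m$ points, and nothing is assumed about their position. The quotient is then a sphere with $2m$ marked points, so the conformal type is a priori free to vary in $4m-6$ real dimensions. Every Lawson surface of genus at least two is covered. Corollary \ref{large} settles the case left open in \cite{KS}, and Corollary \ref{flap} is the linearized statement. We do not treat half-turns or surfaces without symmetry. In particular the classification of surfaces of index at most seven, proposed in \cite{KW1} (see also \cite{Carlotto}), is not achieved here.

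The proof has two parts. We first produce mirrors, by Alexandrov reflection as in \cite{Schoen}. The moving mirror turns about the axis, so it has no starting position. We replace one by a real-valued mirror angle, built from Ros's two-piece property \cite{Ros} and the secant map used by H.~Hopf for the Umlaufsatz.

We then show that each of our surfaces is a strict local maximum of the normalized first eigenvalue among metrics with dihedral symmetry. Since all critical points turn out to be of this kind, a mountain pass argument leaves room for only one. This part uses the balancing method of Hersch \cite{Hersch} and Montiel--Ros \cite{MR}, and the comparison of area and energy of Ejiri--Micallef \cite{EM}, applied equivariantly as in \cite{KS}. Our nodal arguments for the first eigenvalue owe their idea to \cite{CS,KM}. The variational setting follows \cite{KKMS}, and the regularization by bounded densities follows \cite{KNPP}.

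\subsection*{Notation and conventions}

We write points of $\Sph^3\subset\C^2$ as $(z,w)$, and set $C=\{w=0\}$, $\theta=\arg z$ and $\varphi=\arg w$. A dot denotes the Euclidean product. Throughout,
\[
k\ge3,\qquad \beta=\pi/k,\qquad \Lambda=\{re^{i\vartheta}: r\ge0,\ 0\le\vartheta\le\beta\},
\]
\[
\rot(z,w)=(z,e^{2i\beta}w),\qquad \refl_\alpha(z,w)=(z,e^{i\alpha}\bar w).
\]
We denote by $G$ the dihedral group generated by $\rot$ and $\refl_0$. The energy of a map is $E(f)=\int|\nabla f|^2$. A minimal surface has unit normal $\nu=(\nu_z,\nu_w)$ and second variation
\[
Q(u)=\int|\nabla u|^2-(|A|^2+2)u^2 .
\]
Recall that $\Delta\nu+|A|^2\nu=0$. Near a zero, a nontrivial solution of $\Delta u+Uu=0$ with $U$ bounded has a homogeneous harmonic polynomial as leading term \cite{HW}. After a linear change of coordinates the same is true of the difference of two minimal graphs. We pass to subsequences without comment.

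\section{Mirrors from a rotation}

\subsection*{The quotient surface}

Let $M\subset\Sph^3$ be a closed embedded minimal surface of genus $g$, invariant under $\rot$ and meeting $C$. It is connected and separates $\Sph^3$. Since $k\ge3$, its tangent plane at a point of $C$ is the $w$-plane. So $M$ crosses $C$ orthogonally in an even number $2m$ of points. If $P=M/\langle\rot\rangle$ has genus $\gamma$, the Riemann--Hurwitz formula gives
\begin{equation}\label{RH}
g=k\gamma+(m-1)(k-1).
\end{equation}
From now on $m\ge2$ and $\gamma=0$. By \cite{Ros}, every great sphere divides $M$ into exactly two connected pieces.

\begin{lemma}[Orders of vanishing]\label{zeros}
Let $\Z_k$ act conformally on a closed Riemann surface, freely away from its fixed points, with quotient a sphere. Let $u$ be an invariant solution of $\Delta u+Uu=0$, with $U$ bounded, which has two nodal domains. Then a zero of $u$ has order $k$ if it is a fixed point, and order one otherwise.
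\end{lemma}

\begin{proof}
At a fixed point the order is a multiple of $k$. If the claim fails, the zero is surrounded in the quotient by at least four sectors of alternating sign. Join two positive sectors through the positive domain. This gives a Jordan curve through the zero which separates two negative sectors, a contradiction.
\end{proof}

\begin{lemma}[Meridians]\label{meridians}
Let $(z,w)$ be a $\rot$-equivariant minimal immersion of a surface as in Lemma \ref{zeros}, with quotient $P$. Assume that $w$ vanishes only at the fixed points and that $e\cdot z$ has two nodal domains for every unit $e\in\C$. Then $z$ has exactly two zeros $N,S$ on $P$, both nondegenerate. The map $\theta:P\setminus\{N,S\}\to\R/2\pi\Z$ is a trivial $C^1$ bundle whose fibres, the \emph{meridians}, are arcs from $N$ to $S$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{zeros} to all the functions $e\cdot z$. We find that $dz$ is invertible where $z=0$, that $d\theta\neq0$ where $zw\ne0$, and that near a fixed point
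\begin{equation}\label{branch}
\theta=\Theta(w)=\theta_0+\Re(cw^k)+O(|w|^{k+1}),\qquad c\neq0 .
\end{equation}
Use $\omega=w^k$ as a chart on $P$ at the fixed points. Then $\theta$ is a $C^1$ submersion away from the zeros of $z$. Each zero has index one for $d\theta$, so there are two. Replacing them by their circles of directions gives a compact annulus. On it $\theta$ is a submersion which is a diffeomorphism on each boundary circle, and the claim follows.
\end{proof}

\subsection*{Alexandrov reflection about the axis}

\begin{prop}[Existence of a mirror]\label{mirror}
$\refl_\alpha M=M$ for some $\alpha$.
\end{prop}

\begin{proof}
\emph{Step 1: the mirror angle.}
Since $M$ is embedded, $(z,\omega)$ is injective on $P$. On a meridian, $z$ is determined by $|\omega|$. Hence $\omega$ maps each closed meridian to a simple arc, regular in its interior, with endpoints $\omega(N)\neq\omega(S)$ independent of $\theta$.

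Parametrize the meridians by $s\in[0,1]$. For $s<s'$ consider the direction of the secant $\omega(\theta,s')-\omega(\theta,s)$, and for $0<s=s'<1$ the tangent direction. This direction is continuous in $(\theta,s,s')$. The parameter space retracts to the circle $s=0$, $s'=1$, on which the direction is constant. So it has a continuous real argument $\tau$.

Let $Z\subset P\times P$ consist of
\begin{itemize}
\item the pairs $(p,p')$ with $z(p)=z(p')$ and $p$ preceding $p'$ on a closed meridian, and
\item the pairs $(p,p)$ where $p$ lies on $C$ or $\partial_\varphi$ is tangent to $M$ at $p$.
\end{itemize}
At all other points $z$ is locally injective on $P$, so $Z$ is compact. The function
\[
\alpha=(2\tau-\pi)/k
\]
is continuous on $Z$. For a pair not on $C$ we have $|\omega(p)|=|\omega(p')|$, so $\arg\omega(p)+\arg\omega(p')\equiv k\alpha$ modulo $2\pi$. This says that $\refl_\alpha$ carries a lift of $p$ to a lift of $p'$. Conversely, suppose $x$ and $\refl_t x$ lie on $M$ and have distinct images in $P$. Then these images, suitably ordered, form a pair in $Z$ with $\alpha\equiv t$ modulo $2\beta$.

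\emph{Step 2: the maximum principle.}
Let $\alpha$ attain its maximum at $(p,p')$. After a rotation about $C$ we may assume that the maximum is $0$. Suppose $\refl_0M\ne M$. By analyticity the two surfaces then share no open set. In each of the three possible cases we find $x,\refl_tx\in M$, with $t>0$ small, whose images form a pair of distinct points close to $(p,p')$. By continuity $\alpha=t$ at that pair, a contradiction.

\emph{Case $p\neq p'$.} The surfaces $M$ and $\refl_0M$ meet at a lift of $p'$. By the strong maximum principle, every small disc of $\refl_0M$ about this point has points on both sides of $M$. This persists for $\refl_tM$ with $t$ small, so $\refl_tM$ meets $M$ nearby.

\emph{Case $p=p'\notin C$.} Take the lift of $p$ with $\varphi=0$. Near it $M$ is a graph $h=h(y,\varphi)$, where $(y,h)$ are affine coordinates in the $z$-plane and $h_\varphi(0,0)=0$. The difference $\delta=h(y,\varphi)-h(y,-\varphi)$ solves a linear elliptic equation. It vanishes on $\varphi=0$, and $\delta_\varphi(0,0)=0$. By Hopf's lemma it takes both signs in every half-disc $\{\varphi>0\}$ about the origin. For small $t>0$ so does $h(y,\varphi)-h(y,t-\varphi)$ in the region $\varphi>t/2$, and a zero gives the required pair.

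\emph{Case $p=p'\in C$.} Here $\tau=\pi/2$, so $c$ is real in \eqref{branch}. The difference $\delta=\Theta(w)-\Theta(\bar w)$ is $\rot$-invariant, odd under conjugation, and of order greater than $k$. Its leading term is therefore $c'\Im w^{kl}$ with $l\ge2$ and $c'\neq0$. Along a ray on which $\Im w^k\ne0$, the equation $\Theta(e^{it}\bar w)=\Theta(w)$ has a solution
\[
t=\frac{c'\Im w^{kl}}{ck\Im w^k}+o(|w|^{kl-k}).
\]
Since $\sin l\vartheta/\sin\vartheta$ changes sign, we can choose the ray so that $t>0$.
\end{proof}

We rotate $M$ so that it is $G$-invariant.

\begin{cor}[The fundamental disc]\label{disc}
$D=M\cap\{w\in\Lambda\}$ is a closed disc. The points of $M\cap C$ divide $\partial D$ into $2m$ sides, which lie alternately in $\{\varphi=0\}$ and $\{\varphi=\beta\}$. Moreover $\theta:\partial D\to\R/2\pi\Z$ is a homeomorphism.
\end{cor}

\begin{proof}
$\refl_0$ induces an anticonformal involution of the sphere $P$ with fixed set $\{\Im\omega=0\}$. This set is therefore a circle, and it bounds the discs $\{\pm\Im\omega\ge0\}$. The disc $\{\Im\omega\geq0\}$ is the homeomorphic image of $D$. Along the circle $\omega$ changes sign exactly at the points of $C$. The involution preserves $z$, so it cannot fix the nondegenerate zero $N$. It therefore reverses each meridian and fixes exactly one point on it.
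\end{proof}

\section{First eigenfunctions with dihedral symmetry}

\subsection*{The space of metrics}

Let $\Tcal\cong\R^{2m-3}$ be the space of cyclically ordered \emph{vertices} $p_1,\dots,p_{2m}$ on the boundary of the unit disc, modulo M\"obius transformations. Let $F^+$ and $F^-$ be the unions of the odd and of the even sides. Glue $2k$ copies of the disc, so that $\refl_0$ fixes $F^+$ and $\rot\refl_0$ fixes $F^-$. This gives a closed Riemann surface with a $G$-action and fundamental domain $D$. If $\zeta$ is a half-plane coordinate on $D$, then $\xi=(\zeta-p_j)^{1/k}$ is a coordinate on the closed surface at $p_j$.

We identify all these surfaces with one smooth $G$-surface $\Sigma$. To do so we use diffeomorphisms of the Riemann sphere which depend smoothly on $p\in\Tcal$, commute with reflection in the circle, and are conformal near the vertices. Fix an invariant area form on $\Sigma$, and let $g_p$ be the metric with this area form in the conformal class $p$.

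Let $\Xcal$ be the set of pairs $(p,V)$, where $p\in\Tcal$ and $V\ge0$ is bounded and $G$-invariant with $\int_\Sigma V=1$. Its metric $d$ is the sum of the distance in $\R^{2m-3}$ and the Kantorovich distance, which metrizes weak convergence of measures. Set
\[
\lambda(p,V)=\inf\Big\{E_{g_p}(u):\ \int_\Sigma Vu=0,\ \int_\Sigma Vu^2=1\Big\}.
\]
Multiples of minimizers are called \emph{first eigenfunctions}. They solve $\Delta u+\lambda Vu=0$. Since $\Sigma$ covers the sphere with degree $k$, we have $\lambda\le8\pi k$ \cite{YY}.

The $\rot$-invariant functions split into the Neumann and the Dirichlet problem on $D$. Let $\lambda'$ be the lowest eigenvalue on the functions whose $\rot$-average is zero. A map $w:\Sigma\to\C$ is called \emph{equivariant} if $w\circ\rot=e^{2i\beta}w$ and $w\circ\refl_0=\bar w$.

\begin{lemma}[The ground state lies in the sector]\label{sector}
The following hold for $(p,V)\in\Xcal$.
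\\
(i) The $\lambda'$-eigenspace is spanned by the components of an equivariant $w$ with $w(D)\subset\Lambda$. Every nonzero equivariant eigenfunction mapping $D$ into $\Lambda$ is a multiple of $w$.
\\
(ii) $w$ vanishes only at the vertices, and it maps the interior of $D$ into the interior of $\Lambda$. At the vertices $dw$ is a similarity, whose orientation alternates along $\partial D$.
\\
(iii) The first Dirichlet eigenvalue of $D$ is greater than $\lambda'$.
\\
(iv) The $G$-invariant first eigenfunctions span a space of dimension at most two.
\end{lemma}

\begin{proof}
We note first that a nonzero equivariant eigenfunction cannot have constant argument on an open set. By unique continuation its image would lie in a line, and no line is invariant under rotation by $2\beta$.

Decompose the $\lambda'$-eigenspace under $G$. Each summand gives a minimizer $u:D\to\C$ which is real on $F^+$ and lies in $e^{ij\beta}\R$ on $F^-$, for some $1\le j\le k/2$. Let $T_j:\C\to\Lambda$ preserve the modulus and act on the argument modulo $\pi$ as follows: it maps $[0,j\beta]$ linearly onto $[0,\beta]$, and $[j\beta,\pi]$ linearly back to $0$. The slopes are $1/j$ and $-1/(k-j)$. So $T_ju$ is equivariant and is again a minimizer. Where the slope has modulus less than one, the argument must be locally constant. By the first paragraph, $j=1$ and $u(D)\subset\Lambda\cup-\Lambda$.

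Let $w=T_1u$. The functions $\ell_0=\Im w$ and $\ell_1=\Im(e^{i\beta}\bar w)$ are nonnegative on $D$, hence positive in its interior. Thus $u=\pm w$. Two independent minimizers would have a combination whose imaginary part vanishes at an interior point, so $w$ is unique up to a factor. Two nonzero vectors of $\Lambda$ have positive product, so no other equivariant eigenfunction maps $D$ into $\Lambda$. This proves (i).

If $w$ vanished at an interior point of a side in $F^+$, Hopf's lemma for $\ell_0$ and $\ell_1$ would contradict the Neumann condition for $\Re w$. The same applies to $F^-$. At a vertex, equivariance makes the leading term of $w$ a multiple of a power of $\xi$ or of $\bar\xi$. It maps a sector of angle $\beta$ into $\Lambda$, so it is linear. This proves (ii).

A real function on $D$ vanishing on $\partial D$ is a competitor for $\lambda'$, and by the first paragraph it is not a minimizer. This proves (iii). For (iv), Courant's theorem and Lemma \ref{zeros} show that an invariant first eigenfunction is determined by its value and tangential derivative at an interior point of a side.
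\end{proof}

\subsection*{Minimal points}

\begin{definition}[Minimal points]
We call $(p,V)\in\Xcal$ \emph{minimal} if there is a smooth, weakly conformal, $G$-equivariant map $f=(z,w):(\Sigma,g_p)\to\Sph^3$ whose components are first eigenfunctions. Then $f$ is harmonic, $|\nabla f|^2=\lambda V$, and $\lambda=2\area(f)$. We choose the sign of $w$ so that $w(D)\subset\Lambda$.
\end{definition}

\begin{prop}[The first eigenvalue]\label{first}
The surface $M$ of Corollary \ref{disc} has first Laplace eigenvalue $2$. Hence it defines a minimal point.
\end{prop}

\begin{proof}
Use the induced metric and the constant weight. By Lemma \ref{sector}, $\lambda'=2$ and the Dirichlet eigenvalues of $D$ exceed $2$. It remains to show that $q(u)=\int_D|\nabla u|^2-2u^2$ has index one on $H^1(D)$.

Let $u_0$ solve $\Delta u_0+2u_0=0$ in $D$ with $u_0=|z|$ on $\partial D$. We have $\Delta|z|+2|z|=|z||\nabla\theta|^2$, and $\partial_n|z|=0$ for the outward conormal. The maximum principle and Hopf's lemma give $u_0>|z|$ in the interior and $\partial_nu_0<0$ on the open sides. So $\rho=-\partial_nu_0/u_0$ is a bounded weight on $\partial D$, positive away from the vertices. Consider the Steklov problem
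\[
\Delta u+2u=0\ \text{ in }D,\qquad \partial_nu=s\rho u\ \text{ on }\partial D.
\]
Its number of negative eigenvalues is the index of $q$. Its ground state is $u_0$, with $s=-1$, and the components of $z$ have $s=0$.

Suppose the second eigenvalue is negative, with eigenfunction $u_1$. Then
\[
\int_{\partial D}\rho\,u_1|z|\,T(\theta)=0
\]
for every trigonometric polynomial $T$ of degree at most one. By Courant's theorem $u_1$ has two nodal domains, so it changes sign at most twice on $\partial D$. As $\theta$ is a homeomorphism on $\partial D$, we can choose $T\neq0$ with $u_1T\ge0$. Then $u_1=0$ on $\partial D$, which is impossible.
\end{proof}

The minimal points produced in Section \ref{S:uniq} are not known in advance to be embedded. The next lemma supplies what we need about them.

\begin{lemma}[Graphical property]\label{graph}
At a minimal point the following hold.
\\
(i) $f$ is an immersion, $w\not\equiv0$, and $z$ has a nondegenerate zero in the interior of $D$.
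\\
(ii) The Jacobi field $\nu_w\cdot iw$ has no zero in the interior of $D$.
\end{lemma}

\begin{proof}
A weakly conformal map into a circle is constant, so $w\not\equiv0$. Suppose the components of $z$ are linearly dependent. Then $f$ is a holomorphic or antiholomorphic map to a great sphere. By Lemma \ref{sector}(ii) it sends consecutive vertices to opposite poles. So a component of $z$ changes sign at least four times on $\partial D$, and it has at least three nodal domains. This contradicts Courant's theorem.

Hence every $e\cdot z$ has two nodal domains. By Lemma \ref{zeros}, $f$ has no branch point away from the vertices, and by Lemma \ref{sector}(ii) it has none at the vertices. Lemma \ref{meridians} now gives nondegenerate zeros of $z$. By symmetry they do not lie on $\partial D$. This proves (i).

We claim that $\nu_w\cdot i\ne0$ in the interior of $D$. Otherwise a nontrivial function $u=e\cdot z+t\Re w$, with $e\in\C$ and $t\ge0$, vanishes with its gradient at an interior point. We have $\partial_n\Re w=0$ on $F^+$ and $\partial_n\Re w\le0$ on $F^-$. So for each component $\Omega$ of $D\cap\{u>0\}$,
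\[
\int_\Omega|\nabla u|^2-\lambda Vu^2=\int_{\Omega\cap\partial D}u\,\partial_nu\le0 .
\]
If there were two components, a combination of the restrictions of $u$ would have $V$-mean zero. It would be a first eigenfunction vanishing on an open set. So there is only one. As in Lemma \ref{zeros}, a Jordan curve through the critical zero then encloses a nodal domain of $u$ compactly contained in the interior of $D$. This contradicts Lemma \ref{sector}(iii).

In the same way $\nu_w\cdot ie^{i\beta}\neq0$. At the zero of $z$ the vector $\nu_w$ is a real multiple of $iw$, so the two products have the same sign. Since $iw$ is a positive combination of $i$ and $ie^{i\beta}$, (ii) follows.
\end{proof}

\section{The second variation at a minimal point}

\subsection*{Unstable directions}

\begin{prop}[Lower bound for the index]\label{lower}
At a minimal point, $Q$ is negative definite on a space $\Ncal$ of smooth $G$-invariant functions of dimension $2m-1$.
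\end{prop}

\begin{proof}
Use the induced metric and write $n=\nu_z$. This complex function solves $\Delta n+|A|^2n=0$ with the Neumann condition on $\partial D$.

\emph{Step 1: the zeros of $n$.}
At a vertex $|n|=1$. On an open side $\nu_w$ is parallel to $w\neq0$, so $\nu\cdot f=0$ forces $n\ne0$. In the interior, Lemma \ref{graph}(ii) shows that $z$ is a local diffeomorphism and that $D$ is locally a graph $\varphi=\varphi(z)$. The vector $n$ is the image of $\nabla_z\varphi$ under a definite matrix. Constants also solve the equation of these graphs, so the zeros $y_1,\dots,y_r$ of $n$ in $D$ are saddles of $\varphi$, of indices $-d_i<0$. On $\Sigma$ the form $d\varphi$ has index one at each vertex, so
\[
2m-2k\sum d_i=2-2(m-1)(k-1),\qquad\text{that is}\qquad\sum d_i=m-1 .
\]
In an oriented conformal coordinate $\zeta$ at $y_i$ we have $n=c_1\zeta^{d_i}+c_2\bar\zeta^{d_i}+O(|\zeta|^{d_i+1})$. Here $|c_1|\ne|c_2|$, and the sign of $|c_1|-|c_2|$ is the same for all $i$.

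\emph{Step 2: the conjugate function.}
Let $\psi=\arg n$. The form $|n|^2d\psi=\Im(\bar n\,dn)$ is coclosed and has no flux through $\partial D$. So there is a function $a$ with $da=\pm*|n|^2d\psi$ and $a=0$ on $\partial D$. Choose the sign so that
\[
a=a_i-b_i|\zeta|^{2d_i}+O(|\zeta|^{2d_i+1})\quad\text{near }y_i,\qquad b_i>0.
\]
Away from the zeros, $\dive(|n|^{-2}\nabla a)=0$. Hence $a>0$ in the interior, and its other interior critical points are saddles, of indices $-s_l<0$. By Hopf's lemma $da\neq0$ on the open sides. At a vertex, $a$ has leading term a multiple of $\Im\xi^k$, so $da\ne0$ there too in the coordinate of the disc. The Poincar\'e--Hopf theorem gives
\[
\sum s_l=r-1.
\]

The level curves of $\psi$ are the gradient lines of $a$. Those which end at $y_i$ are labelled by a lift $\psi_i\in\R/2\pi d_i\Z$ of $\psi$. With finitely many exceptions, every gradient line runs from $\partial D$ to some $y_i$. The exceptions have an end at a saddle.

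\emph{Step 3: the test functions.}
For each $i$ choose a real trigonometric polynomial $h_i$ of degree at most $d_i$ in $\psi_i/d_i$. On the line with label $\psi_i$ set $h=h_i(\psi_i)$. These choices form a space of dimension $\sum(2d_i+1)$.

Let $\Gamma$ be a component of the union of the saddles and the exceptional lines, the points $y_i$ being omitted. A saddle of index $-s$ emits $s+1$ ascending lines. Since $\Gamma$ is connected, at most $1+\sum_\Gamma s_l$ of its lines end at zeros of $n$. We require $h$ to take the same value on all of these, and we give it that value on $\Gamma$. Altogether this imposes at most $r-1$ linear conditions, which leaves a space of dimension at least $2m-1$.

Gradient lines starting near a point of $\Gamma$ subconverge to broken lines in $\Gamma$. So $h$ is continuous away from the $y_i$. Also $|\nabla h|\le c|\nabla\psi|$ for some constant $c$, so $u=|n|h$ is Lipschitz. Now use
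\[
\Delta|n|+|A|^2|n|=|n||\nabla\psi|^2,\qquad |n|^2|\nabla\psi|^2\,d\!\area=|da\wedge d\psi|.
\]
Integration by parts gives
\[
\int_D|\nabla u|^2-|A|^2u^2=\int_D|n|^2\big(|\nabla h|^2-|\nabla\psi|^2h^2\big)
=\sum_ia_i\int_0^{2\pi d_i}(h_i'^2-h_i^2)\,d\psi_i\le0,
\]
because no frequency of $h_i$ exceeds one. The $G$-invariant extension of $u$ therefore has $Q(u)\le-2\int u^2$. Approximating a basis by smooth invariant functions completes the proof.
\end{proof}

\subsection*{Minimal points are strict local maxima}

Fix a minimal point $x=(p,V)$. The invariant holomorphic quadratic differentials on $\Sigma$ are the real quadratic differentials on the sphere with at most simple poles at the vertices. They form the cotangent space of $\Tcal$. Hence every invariant infinitesimal change of conformal structure is uniquely the sum of a variation of $g_p$ and a Lie derivative.

So to each smooth invariant function $u$ we can assign, linearly, a vector $v_u\in T_p\Tcal$ and an invariant vector field $X_u$ with the following property. If
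\[
Y_u=u\nu+df(X_u),\qquad f_u=\frac{f+Y_u}{|f+Y_u|},
\]
then $f_u$ is conformal for $g_{p+v_u}$ up to an error quadratic in $u$. Energy and twice the area differ by a term quadratic in this error. Thus, on any finite-dimensional space of functions $u$,
\begin{equation}\label{expand}
E_{g_{p+v_u}}(f_u)=2\area(f_u)+O(|u|^4)=\lambda(x)+Q(u)+O(|u|^3).
\end{equation}
The $w$-component of an equivariant map has $V$-mean zero. So the linear map
\[
\Pi(u)=\Big(v_u,\int_\Sigma VY_u\Big)
\]
takes its values in $\R^{2m-3}\times\C$. If $\Pi(u)=0$, we compare \eqref{expand} with the second variation of the energy for the fixed metric $g_p$ and obtain
\begin{equation}\label{kernel}
Q(u)=\int_\Sigma|\nabla Y_u|^2-\lambda V|Y_u|^2\ge0 .
\end{equation}
By Proposition \ref{lower}, $\Pi$ is therefore an isomorphism on $\Ncal$.

\begin{prop}[Strict local maximality]\label{locmax}
If $x$ is minimal, then for every sufficiently small $r>0$
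\[
\sup\{\lambda(y):y\in\Xcal,\ d(x,y)=r\}<\lambda(x).
\]
\end{prop}

\begin{proof}
The map $u\mapsto(p+v_u,\int Vf_u)$ is a diffeomorphism on a small ball of $\Ncal$. Shrink the ball so that the right side of \eqref{expand} is at most $\lambda(x)-c|u|^2$ on it, with $c>0$. If $y=(p',V')$ is close to $x$, then $\int V'f_u$ is uniformly close to $\int Vf_u$. By degree theory there is $u$ in the ball with $p+v_u=p'$ and $\int V'f_u=0$. Testing with the components of $f_u$ gives
\[
\lambda(y)\le E_{g_{p'}}(f_u)\le\lambda(x)-c|u|^2 .
\]

Suppose that $y_j=(p^j,V_j)$ are this close to $x$ and that $\lambda(y_j)\to\lambda(x)$. Then $u_j\to0$ and $p^j\to p$. The form $q_j(Y)=E_{g_{p^j}}(Y)-\lambda(y_j)\int V_j|Y|^2$ is nonnegative on maps of $V_j$-mean zero, and $q_j(f_{u_j})\to0$. By the Cauchy--Schwarz inequality, $q_j(f_{u_j},\chi f)\to0$ for every smooth function $\chi$. Since $\int\nabla f\cdot\nabla(\chi f)=\lambda(x)\int\chi V$, this says that $\int\chi V_j\to\int\chi V$. So $y_j\to x$, and the claim follows.
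\end{proof}

\section{Uniqueness}\label{S:uniq}

\subsection*{Forces at the vertices}

Let $f=(z,w)$ be equivariant, with $\Delta f+\lambda Vf=0$. In a half-plane coordinate $\zeta$ on $D$ let $H=\partial f\cdot\partial f$, where the product is complex bilinear. Then $H$ is real on the sides.

Suppose $f$ is a harmonic map into $\Sph^3$ near $p_j$. Then $H\,d\zeta^2$ lifts to an invariant holomorphic differential there. So $H$ has at most a simple pole at $p_j$, with a real residue $\rho_j$. This residue is computed from the derivatives $\partial_\xi^lf(p_j)$ with $1\le l\le k-1$, and those of $z$ vanish by invariance. Hence $\rho_j=\rho_j(w)$ is a fixed quadratic expression in the $(k-1)$-jet of $w$. The same expression gives the residue of $\partial w\,\partial\bar w$ when $w$ is a harmonic function.

Let $X$ be a vector field on the disc which is tangent to the boundary and holomorphic near the vertices. Assume that $f$ is harmonic into $\Sph^3$ near each vertex where $X\neq0$. If $f$ is transported by the flow of $X$, the derivative of its energy on $D$ is, by Stokes' theorem,
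\begin{equation}\label{stress}
-8\Re\int_DH\,\bar\partial X=4\pi\sum_j\rho_jX(p_j)-\lambda\int_DV\,X\cdot\nabla|f|^2 .
\end{equation}
The next lemma says that spreading out a cluster of vertices increases the energy.

\begin{lemma}[Clusters]\label{cluster}
Consider a sequence of domains exhausting the closed upper half-plane. Suppose each contains $l\ge2$ vertices, which converge to $t_1<\dots<t_l$, and that the boundary intervals belong alternately to $F^+$ and $F^-$. Let $w_i$ be nonzero equivariant solutions of $\Delta w_i+U_iw_i=0$ which map these domains into $\Lambda$. Assume that $U_i\to0$ locally smoothly, in the coordinates $\xi$ near the vertices. Then for large $i$ the sum of $\rho_j(w_i)p_j$ over these vertices is positive.
\end{lemma}

\begin{proof}
In $\Lambda$ we have $|w|\le2\,e\cdot w$ for every unit $e\in\Lambda$. Near a side, the component of $w_i$ along the corresponding ray extends evenly to a positive solution. So Harnack's inequality applies to $|w_i|$ away from the vertices, and the maximum principle gives bounds near them. After normalization, $w_i$ converges smoothly to a nonzero harmonic map $w$ of the half-plane into $\Lambda$.

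The function $\partial w\,\partial\bar w$ extends meromorphically to $\C$, with at most simple poles at the $t_j$. It suffices to show that it equals $c\zeta^{-2}+O(\zeta^{-3})$ at infinity with $c>0$, since then $\sum\rho_j(w)t_j=c$. Write $\zeta=re^{i\vartheta}$. We may reflect $\Lambda$ across its bisector, so we may assume that the far positive axis lies in $F^+$.

Suppose $l$ is even. For large $r$ expand $\Re w$ in cosines and $\Im w$ in sines of $\vartheta$. Since $|w|\le2\Re w$, all coefficients are bounded by a multiple of the zeroth one. Hence $w=a\log r+b+O(r^{-1})$ and $c=a^2/4$. If $a=0$, Green's formula shows that $w$ is constant, hence zero. So $c>0$.

Suppose $l$ is odd. Expand $w$ with real coefficients in the functions $e^{i(j+1/k)\vartheta}$, $j\in\Z$, which are orthogonal on $(0,\pi)$. Since $|w|\le2w\cdot e^{i\vartheta/k}$, all coefficients are bounded by a multiple of the one with $j=0$. As $k\ge3$, we have $|j+1/k|>1/k$ for $j\ne0$. So the other modes decay, and
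\[
w=(ar^{1/k}+br^{-1/k})e^{i\vartheta/k}+O(r^{1/k-1}),\qquad c=-ab/k^2 .
\]
On the half-disc of radius $r$, Green's and Stokes' formulas give
\[
\int|\nabla w|^2=\frac\pi ka^2r^{2/k}+o(1),\qquad
2\int\det dw=\frac\pi k\big(a^2r^{2/k}+2ab\big)+o(1).
\]
Subtracting, we get $4\int|\bar\partial w|^2=-2\pi ab/k$. The map $w$ is not holomorphic, because as in Lemma \ref{sector}(ii) it has opposite orientations at $t_1$ and $t_2$. So $c>0$.
\end{proof}

\subsection*{A penalized problem}

Write $p_{ab}=|p_a-p_b|$ and define
\[
\Phi(p)=\sum_{a<b<c<d}\log\frac{p_{ac}^2\,p_{bd}^2}{p_{ab}\,p_{bc}\,p_{cd}\,p_{da}} .
\]
Each term equals $-\log(\chi(1-\chi))$ for a cross-ratio $\chi\in(0,1)$. So $\Phi$ is a smooth, positive, proper function on $\Tcal$. For $\kappa>0$ and $B$ large we consider
\[
\Fcal=\lambda-\kappa\Phi\qquad\text{on}\qquad\Xcal_B=\{(p,V)\in\Xcal:V\le B\}.
\]
This function is continuous and its superlevel sets are compact. So the deformation lemma and the mountain pass theorem for continuous functions on metric spaces \cite{CDM} apply to $-\Fcal$. Here a point is \emph{critical} if no continuous deformation of a neighbourhood, of bounded speed, increases $\Fcal$ at a uniform positive rate.

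\begin{lemma}[Critical points]\label{KKT}
At a critical point $(p,V)$ of $\Fcal$ there is an equivariant map $f=(z,w):\Sigma\to\C^2$ by first eigenfunctions, with $w(D)\subset\Lambda$, such that
\[
|f|\le1,\qquad V=B\ \text{ a.e. on }\{|f|<1\},\qquad \partial_pE_{g_p}(f)=\kappa'\,d\Phi\quad\text{for some }\kappa'\in(0,\kappa].
\]
\end{lemma}

\begin{proof}
The lower derivative of $\lambda$ in the direction $(v,V'-V)$ is at least the minimum of
\[
\partial_vE_{g_p}(u)-\lambda\int u^2(V'-V)
\]
over the first eigenfunctions with $\int Vu^2=1$. This minimum is lower semicontinuous in $(p,V)$. If it exceeded $\kappa\,d\Phi(v)$ for some $v$ and some admissible $V'$, then translating by $v$ and moving linearly towards $V'$ would show that the point is not critical.

By the minimax theorem there is therefore a vector $F$ of first eigenfunctions such that
\[
\int V|F|^2=1,\qquad \partial_pE_{g_p}(F)=\kappa\,d\Phi,\qquad \int|F|^2(V'-V)\ge0\ \text{ for all admissible }V'.
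\]
Averaging over $G$ and using Lemma \ref{sector}, we may take $F$ equivariant with values in $\C^2$.

The last condition gives a number $t$ with $|F|^2\ge t$ a.e. on $\{V<B\}$ and $|F|^2\le t$ a.e. on $\{V>0\}$. In particular $t\ge1$. On the open set $\{|F|^2>t\}$ the function $|F|^2$ is subharmonic, so this set is empty. Take $f=F/\sqrt t$.
\end{proof}

We will use the following consequence of logarithmic cut-off. If a weak limit of measures $V_i$ has an atom and is not a Dirac mass, then their first eigenvalues tend to zero.

\begin{lemma}[The bound on the density is inactive]\label{exact}
Fix $\kappa,\epsilon>0$. If $B$ is large enough, then $|f|\equiv1$ at every critical point with $\Fcal\ge\epsilon$. So $f$ is a smooth harmonic map into $\Sph^3$.
\end{lemma}

\begin{proof}
Suppose $B_i\to\infty$ and the sets $A_i=\{|f_i|<1\}$ are nonempty. The conformal structures converge in $\Tcal$, the densities converge weakly to a measure $\mu$, and $A_i$ has area at most $1/B_i$. For smooth $\chi\ge0$,
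\[
\int\chi|\nabla f_i|^2=\lambda_i\int\chi V_i|f_i|^2+\frac12\int(|f_i|^2-1)\Delta\chi\le8\pi k\int\chi\,d\mu+o(1).
\]
By Lemma \ref{reg}, $A_i$ eventually avoids every compact set which contains no atom of $\mu$. So $\mu$ has an atom and is a Dirac mass. By invariance it sits at a vertex $q$. Away from $q$ the maps $f_i$ are harmonic with energy tending to zero, so $V_i\to0$ smoothly there \cite{SU}.

Place $q$ at $\zeta=\infty$ and take $X=\zeta\partial_\zeta$ in \eqref{stress}. This field lifts smoothly near $q$, with negative divergence there. Hence for large $i$
\[
4\pi\sum_{p_j\ne q}\rho_j(w_i)p_j=\lambda_iB_i\int_D(1-|f_i|^2)\dive X<0 .
\]
In particular $w_i\not\equiv0$, and this contradicts Lemma \ref{cluster}.
\end{proof}

\begin{lemma}[Compactness]\label{compact}
Let $\kappa_i\to0$, and let $y_i$ be corresponding critical points with $|f_i|\equiv1$ and $\lambda(y_i)\ge\epsilon>0$. Then a subsequence converges smoothly to a minimal point.
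\end{lemma}

\begin{proof}
By \eqref{stress} and Lemma \ref{KKT},
\begin{equation}\label{force}
8\pi k\,\rho_j(w_i)=\kappa_i'\,\partial\Phi/\partial p_j .
\end{equation}
Also $w_i\not\equiv0$, since an invariant harmonic map into a circle descends to the sphere and is constant.

Identify $D$ conformally with the unit disc so that the measure $V_i$ has centre of mass $0$ \cite{Hersch}. The weak limit has no atom. Otherwise it would be the Dirac mass at $0$, and the first Dirichlet eigenvalue would tend to zero, contrary to Lemma \ref{sector}(iii). So the energy of $f_i$ does not concentrate.

The vertices cannot all converge to one point. If they did, one side would fill the limiting boundary. A constant vector along the ray of that side, cut off logarithmically near the point, would then give $\lambda'\to0$.

Suppose the least distance $\delta_i$ between two vertices tends to zero. Let $S$ be the set of vertices at distance $O(\delta_i)$ from such a pair, so that $2\le|S|\le2m-1$. Take convergent half-plane coordinates in which $S$ stays bounded and one of its points is the origin. If $|S|=2m-1$, put the remaining vertex at infinity. Otherwise keep all vertices bounded. Rescale by $1/\delta_i$. The energy on compact sets then tends to zero, so by \cite{SU} Lemma \ref{cluster} applies. Hence
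\[
\sum_{j\in S}\rho_j(w_i)\,p_j>0\qquad\text{for large }i.
\]

On the other hand, consider $\sum_{j\in S}p_j\,\partial\Phi/\partial p_j$. If $|S|=2m-1$, it vanishes by M\"obius invariance. If $|S|\le2m-2$, a term of $\Phi$ contributes $-1+o(1)$ when exactly two of its four indices lie in $S$, and $o(1)$ otherwise. Terms of the first kind exist, so the sum is negative. Both cases contradict \eqref{force}.

Thus the vertices stay apart, and by \cite{SU} the maps $f_i$ converge smoothly. The limit is a harmonic map by first eigenfunctions. By \eqref{force} its Hopf differential has no poles on the sphere, so it vanishes.
\end{proof}

\subsection*{The main theorem}

\begin{prop}[Uniqueness of the minimal point]\label{unique}
$\Xcal$ contains at most one minimal point.
\end{prop}

\begin{proof}
Let $x_1\ne x_2$ be minimal. Let $L$ be the supremum of $\min_\Gamma\lambda$ over the paths $\Gamma$ from $x_1$ to $x_2$ which lie in some $\Xcal_B$. The straight path shows that $L>0$. Proposition \ref{locmax} shows that $L<\min(\lambda(x_1),\lambda(x_2))$.

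For each large $i$ choose a path with $\min\lambda>L-1/i$. Choose $\kappa_i\in(0,1/i)$ so that $\min\Fcal>L-2/i$ on this path and $\Fcal(x_1),\Fcal(x_2)>L$. Then choose $B_i$ so that the path lies in $\Xcal_{B_i}$ and Lemma \ref{exact} holds with $\epsilon=L/2$. The mountain pass level $L_i$ of $\Fcal$ in $\Xcal_{B_i}$ lies in $[L-2/i,L]$.

There is a critical point $y_i$ at this level which is a limit of points on paths whose minima tend to $L_i$. Otherwise the deformation lemma would push such paths above $L_i$. By Lemmas \ref{exact} and \ref{compact}, $y_i$ converges to a minimal point $y$, and $\lambda(y)=L$. In particular $y\neq x_1$.

We have found paths from $x_1$ which come arbitrarily close to $y$ and on which $\lambda\ge L-o(1)$. They cross every small sphere about $y$. This contradicts Proposition \ref{locmax} at $y$.
\end{proof}

\begin{theorem}\label{main}
Let $M\subset\Sph^3$ be a closed embedded minimal surface which is invariant under a rotation of order $k\ge3$ about a great circle, and which meets this circle in $2m\ge4$ points. Then $M$ has genus at least $(m-1)(k-1)$. Equality holds if and only if $M$ is congruent to $\xi_{m-1,k-1}$.
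\end{theorem}

\begin{proof}
The inequality is \eqref{RH}. By its construction \cite{Lawson}, $\xi_{m-1,k-1}$ satisfies the hypotheses with equality. Suppose $M$ does too. By Propositions \ref{mirror} and \ref{first}, after congruences both surfaces define minimal points, with maps $(z_1,w_1)$ and $(z_2,w_2)$. By Proposition \ref{unique} the two points coincide.

Lemma \ref{sector} now gives $w_1=cw_2$ with $c>0$, and $z_1=Tz_2$ with $T$ real linear. At a zero of $z_2$ we find $c=1$. Then $|Tz_2|=|z_2|$ everywhere. Since the image of $z_2$ contains a neighbourhood of $0$, the map $T$ is orthogonal.
\end{proof}

\begin{cor}[Rotations of large order]\label{large}
If a closed embedded minimal surface of genus $g\ge2$ in $\Sph^3$ is invariant under a rotation of order $k>g$ about a great circle, then $k=g+1$ and the surface is congruent to $\xi_{g,1}$. Moreover $\xi_{2,1}$ is, up to congruence, the only closed embedded minimal surface of genus two with a symmetry of order three.
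\end{cor}

\begin{proof}
If the surface misses the axis, the rotation acts on it freely and preserves its sides. Then $k$ divides $g-1$, which is impossible. So \eqref{RH} applies and forces $\gamma=0$, $m=2$ and $k=g+1$. The surface is therefore $\xi_{1,g}$, which is congruent to $\xi_{g,1}$.

An isometry of $\Sph^3$ of order three either acts freely or is a rotation about a great circle. It cannot act freely on a surface of Euler characteristic $-2$.
\end{proof}

Theorem \ref{main} rules out any desingularization of $m$ great spheres through a common circle at unequal angles which has genus $(m-1)(k-1)$, is $k$-fold periodic along that circle, and meets the polar circle in $2m$ points. The argument also gives the infinitesimal version.

\begin{cor}[No flapping at the linearized level]\label{flap}
For $m\ge2$ and $k\ge3$, the Jacobi operator of $\xi_{m-1,k-1}$ has index $2m-1$ and nullity $2$ on $\rot$-invariant functions. Its kernel there is induced by the rotations of the $z$-plane and of the $w$-plane.
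\end{cor}

\begin{proof}
The functions odd under $\refl_0$ give the Dirichlet problem on $D$. By Lemma \ref{graph}(ii) its ground state is the Jacobi field $\nu_w\cdot iw$. So they contribute index $0$ and nullity $1$.

The $G$-invariant functions are the direct sum of $\Ncal$ and $\ker\Pi$, so by \eqref{kernel} their index is $2m-1$. Let $u$ be a $G$-invariant Jacobi field, and choose $u'\in\Ncal$ with $\Pi(u+u')=0$. Then $Q(u')=Q(u+u')\ge0$, so $u'=0$ and equality holds in \eqref{kernel}. By Lemma \ref{sector}, $Y_u=(Tz,cw)$ with $T$ real linear and $c\in\R$. As in the proof of Theorem \ref{main}, the identity $Y_u\cdot f=0$ forces $c=0$ and $T$ skew. So $u$ is a multiple of $\nu_z\cdot iz$, which is nonzero at the vertices.
\end{proof}

\appendix

\section{Regularity for bounded densities}

The following lemma is applied in small conformal charts. There the constant $\lambda B$ is multiplied by a conformal factor, which varies by a ratio of at most two.

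\begin{lemma}[Small energy]\label{reg}
There is $\epsilon_0>0$ with the following property. Let $f$ map the unit disc to $\R^4$, with $|f|\le1$ and $\Delta f+Uf=0$. Assume that $0\le U\le K$, and that $U\ge K/2$ a.e. on $A=\{|f|<1\}$. If $\int(|\nabla f|^2+U)\le\epsilon_0$ and $K>16$, then $|f|=1$ on the disc of radius $1/2$.
\end{lemma}

\begin{proof}
The map $f$ lies in $W^{2,s}_{loc}$ for all $s<\infty$, and $U=|\nabla f|^2$ a.e. outside $A$. So the upper semicontinuous function $e=|\nabla f|^2+K\mathbf 1_{\overline A}$ satisfies $U\le e$ a.e. It suffices to show that $(3/4-|x|)^2e(x)\le1$ for $|x|\le3/4$.

If no $\epsilon_0$ works, rescale a sequence of counterexamples about the maximum points of this quantity. We obtain solutions on the disc of radius $1/2$ with
\[
e\le4,\qquad e(0)=1,\qquad \int(|\nabla f|^2+U)\to0.
\]
Elliptic estimates give $\nabla f\to0$ uniformly on the disc of radius $1/4$. Hence $0\in\overline A$ and the rescaled constants $K$ tend to $1$. The area of $A$ then tends to zero, so $|f|\to1$ uniformly on that disc.

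On the part of $A$ in that disc we eventually have
\[
\Delta(1-|f|^2)=2U|f|^2-2|\nabla f|^2\ge1/2.
\]
Take $x_1\in A$ close to $0$. The function $1-|f|^2-|x-x_1|^2/8$ is subharmonic on that part of $A$, positive at $x_1$, and nonpositive on $\partial A$. So it is positive somewhere on the circle $|x-x_1|=1/8$. This contradicts $|f|\to1$.
\end{proof}

\end{document}
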